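\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\Mod}{\operatorname{Mod}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exa}[theorem]{Example}

\title{Steklov eigenvalues on subgraphs of hyperbolic groups and conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Steklov eigenvalues of the finite subgraphs of a hyperbolic group satisfy a Weinstock-type inequality if and only if the boundary of the group has conformal dimension less than two. The $\ell^p$ form of this result identifies the critical exponent of the Poincar\'e profiles with the conformal dimension, for every one-ended hyperbolic group. As a corollary, the conformal dimension of such groups is monotone under coarse embeddings. In particular, it cannot increase on passing to a hyperbolic subgroup, however distorted.
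\end{abstract}

\maketitle

\section{Introduction}

The Steklov eigenvalues $0=\sigma_1(\Omega)\le\sigma_2(\Omega)\le\cdots$ of a bounded smooth domain $\Omega\subset\R^n$ are the eigenvalues of the Dirichlet-to-Neumann (DtN) operator, which sends a function on $\partial\Omega$ to the normal derivative of its harmonic extension. Two classical upper bounds for them are Weinstock's inequality \cite{We} for simply connected planar domains,
\begin{equation}\label{eq:wein}
\sigma_2(\Omega)\le \frac{2\pi}{\mathrm{L}(\partial\Omega)},
\end{equation}
and Brock's inequality \cite{Br}, which gives $\sigma_2(\Omega)\le C(n)\,\mathrm{vol}(\Omega)^{-1/n}$ in every dimension.

The DtN operator has a counterpart on graphs \cite{HHW,HM}. Let $X$ be an infinite connected graph of bounded degree, called the host graph. For a finite set of vertices $\Omega$, let $\delta\Omega$ be the set of vertices outside $\Omega$ that have a neighbour in $\Omega$. The DtN operator acts on $\R^{\delta\Omega}$, and we write its eigenvalues as
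\[
0=\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots\le\lambda_{|\delta\Omega|}(\Omega).
\]
Han and Hua \cite{HH} proved a Brock-type inequality in $X=\Z^n$, from which $\lambda_2(\Omega)\le C(n)|\Omega|^{-1/n}$ follows. They also showed, by an example built from trees, that this decay depends on the host graph. Perrin \cite{Pe} and Tschanz \cite{Ts1} treated groups of polynomial growth, where the decay is controlled by the degree of growth. Tschanz \cite{Ts2} then asked what happens when the growth is faster. For trees \cite{HeH}, triangle tilings of the hyperbolic plane \cite{Ts2}, planar graphs \cite{LZ}, and graphs of bounded genus or with an excluded minor \cite{ZZ,KS}, one has the analog of \eqref{eq:wein}, namely $\lambda_2(\Omega)\le C/|\delta\Omega|$. All these results use a topological restriction on the graph.

In this paper we determine which hyperbolic groups satisfy this inequality. The answer is given by the (Ahlfors regular) conformal dimension of the boundary. For a compact metric space $Z$, this is the infimum of the numbers $s$ such that $Z$ is quasisymmetric to an Ahlfors $s$-regular space; see \cite{MT}. We work with the class of \emph{hyperbolic host graphs} of Definition~\ref{def:host}. It contains all Cayley graphs of non-elementary hyperbolic groups, and the hyperbolic cones over all compact Ahlfors regular spaces of positive dimension. Each such graph $X$ has a boundary, whose conformal dimension we denote by $Q(X)$. Our main result is the following.

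\begin{theorem}\label{thm:1}
Let $X$ be a hyperbolic host graph. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $Q(X)<2$.
\item There is a constant $C$ such that $\lambda_2(\Omega)\le C/|\delta\Omega|$ for all finite $\Omega\subset X$ with $|\delta\Omega|\ge2$.
\item There is a constant $C$ such that $\lambda_k(\Omega)\le Ck/|\delta\Omega|$ for all finite $\Omega\subset X$ and all $k\le|\delta\Omega|$.
\end{enumerate}
\end{theorem}

Above the threshold the decay is of Brock's type, and the loss with respect to (ii) is polynomial.

\begin{theorem}\label{thm:2}
Let $X$ be a hyperbolic host graph with $Q=Q(X)\ge2$. For every $s>Q$ there is a constant $C$ such that
\[
\lambda_k(\Omega)\le C\left(\frac{k}{|\Omega|}\right)^{2/s}
\]
for all finite $\Omega\subset X$ and all $k\le|\delta\Omega|$. If $Q>2$ and $\beta>\frac{2Q}{3Q-2}$, then there are arbitrarily large finite sets $\Omega$ with $\lambda_2(\Omega)\ge|\Omega|^{-\beta}$.
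\end{theorem}

\begin{rem}
For $Q>2$ the best decay exponent of $\lambda_2$ therefore lies between $\frac2Q$ and $\frac{2Q}{3Q-2}<1$. The value $\frac2Q$ occurs, see Example~\ref{ex:1}. We do not determine the exponent for every group.
\end{rem}

We prove both theorems together with their $\ell^p$ versions. For $p\ge1$, a finite set $A\subset X$ with $|A|\ge2$ and $f\in\R^A$, put
\[
\En_p(f;A):=\sum_{\{x,y\}\subset A,\ x\sim y}|f(x)-f(y)|^p,\qquad
\mu_p(A):=\inf_{f\ \mathrm{nonconstant}}\frac{\En_p(f;A)}{\min_{t\in\R}\sum_{x\in A}|f(x)-t|^p}.
\]
Up to constants, the function
\[
\mathcal P_p(r):=\sup_{2\le|A|\le r}|A|\,\mu_p(A)^{1/p}
\]
is the $L^p$-Poincar\'e profile of Hume, Mackay and Tessera \cite{HMT1}, and $\mathcal P_1$ is equivalent to the separation profile of \cite{BST}. The critical exponent of $X$ is
\[
p_\Lambda(X):=\inf\{p\ge1:\mathcal P_p(r)=O(r^{1-1/p})\}.
\]

\begin{theorem}\label{thm:3}
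Let $X$ be a hyperbolic host graph and $Q=Q(X)$.
\begin{enumerate}[\rm(a)]
\item For $p>1$, we have $\sup_A|A|\,\mu_p(A)<\infty$ if and only if $p>Q$. Hence $p_\Lambda(X)=\max\{1,Q\}$.
\item If $1\le p<Q$ and $\beta>\frac{pQ}{pQ+Q-p}$, then there are arbitrarily large finite sets $A$ with $\mu_p(A)\ge|A|^{-\beta}$.
\end{enumerate}
\end{theorem}

The upper bound on $p_\Lambda$ by the conformal dimension is due to Hume, Mackay and Tessera \cite{HMT1,HMT2}. They obtained equality for rank one symmetric spaces and Bourdon's Fuchsian buildings, whose boundaries carry Poincar\'e inequalities. Hume and Mackay \cite{HuM} obtained equality for cones over products with an interval and for diagonal Heintze groups, together with lower bounds coming from round trees. The question of equality in general comes from these works, and to our knowledge it was open. What is new in Theorem~\ref{thm:3} is the lower bound. It needs no Poincar\'e inequality, no product structure and no attainment of the conformal dimension, and it includes the endpoint $p=Q$.

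A map between connected graphs of bounded degree is \emph{regular} if it is Lipschitz and its fibres have bounded cardinality. Coarse embeddings are regular, and so are inclusions of finitely generated subgroups.

\begin{cor}\label{cor:1}
If there is a regular map $X\to X'$ between hyperbolic host graphs, then
\[
\max\{1,Q(X)\}\le\max\{1,Q(X')\}.
\]
If $H\le G$ are non-elementary hyperbolic groups, then $Q(H)\le Q(G)$.
\end{cor}

For quasi-isometric embeddings and quasiconvex subgroups this is classical, because the boundaries embed quasisymmetrically. A regular map need not induce any map of the boundaries. Earlier obstructions compare $Q(X')$ with other invariants of $X$, such as $p_\Lambda(X)$ or the exponent of $\ell^p$-cohomology in Pansu's work \cite{Pa}.

\begin{cor}\label{cor:2}
The separation profile of a hyperbolic host graph $X$ is $O(r^\varepsilon)$ for every $\varepsilon>0$ if and only if $Q(X)\le1$.
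\end{cor}

Our starting point is the description of the conformal dimension by combinatorial modulus, due to Carrasco Piaggio and to Keith and Kleiner. It provides a large family of paths crossing an annulus in the boundary. These paths may be pairwise disjoint, so they give no Poincar\'e inequality in the boundary. However, each path is joined with bounded energy to every vertex of $X$ that lies above it, simply because it is connected. A vertex lying above many paths thus ties them together. We take such vertices as the boundary vertices of a Steklov problem. The round trees of \cite{HuM} are the model case of this configuration.

Section~\ref{sec:2} collects the definitions and the results that we quote. We prove the upper bounds in Section~\ref{sec:3} and the lower bounds in Section~\ref{sec:4}. Section~\ref{sec:5} completes the proofs and gives examples.

\section{Preliminaries}\label{sec:2}

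We identify a graph with its set of vertices. The letters $c,C$ denote positive constants that may change from line to line. They depend only on the graphs, metrics, maps and exponents that have been fixed.

For a finite set $\Omega$, let $\bar\Omega:=\Omega\cup\delta\Omega$. For $u\in\R^{\bar\Omega}$, let $D_\Omega(u)$ be the sum of $(u(x)-u(y))^2$ over the edges with at least one end in $\Omega$. The DtN operator is the symmetric operator on $\R^{\delta\Omega}$ whose quadratic form at $\varphi$ is $\min\{D_\Omega(u):u|_{\delta\Omega}=\varphi\}$. By the min-max principle,
\begin{equation}\label{eq:minmax}
\lambda_k(\Omega)=\min_{W}\max_{0\ne u\in W}\frac{D_\Omega(u)}{\sum_{\delta\Omega}u^2},
\qquad
\lambda_2(\Omega)=\inf_u\frac{D_\Omega(u)}{\min_t\sum_{\delta\Omega}(u-t)^2}.
\end{equation}
Here $W$ runs over the $k$-dimensional subspaces of $\R^{\bar\Omega}$ that restrict injectively to $\delta\Omega$. Extension by zero shows that $\lambda_k(\Omega)\le C$. The indicator function of a vertex shows that $\mu_p(A)\le C$.

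Part (a) of the next lemma is the monotonicity argument of \cite{HMT1}.

\begin{lem}\label{lem:transfer}
Let $X,X'$ be infinite connected graphs of bounded degree, and let $A\subset X$ be a sufficiently large finite set with $\mu_p(A)>0$.
\begin{enumerate}[\rm(a)]
\item If $\phi:X\to X'$ is regular, there is $A'\subset X'$ with $c|A|\le|A'|\le C|A|$ and $\mu_p(A')\ge c\,\mu_p(A)$.
\item If $|\delta A|\ge2$, then $\lambda_2(A)\ge c\,\mu_2(A)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For every edge $\{x,y\}\subset A$, choose a geodesic from $\phi(x)$ to $\phi(y)$, and let $A'$ be the union of these geodesics. They have bounded length and bounded overlap. Hence for $f\in\R^{A'}$ and $t\in\R$,
\[
\En_p(f\circ\phi;A)\le C\En_p(f;A'),\qquad \sum_{A'}|f-t|^p\le C\sum_A|f\circ\phi-t|^p+C\En_p(f;A').
\]
So $\mu_p(A')^{-1}\le C\mu_p(A)^{-1}+C\le C\mu_p(A)^{-1}$.

(b) Each vertex of $\delta A$ has a neighbour in $A$, so $\sum_{\delta A}(u-t)^2\le C\sum_A(u-t)^2+2D_A(u)$. Now use \eqref{eq:minmax}.
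\end{proof}

Let $(Z,d)$ be a compact, doubling, uniformly perfect metric space, scaled to have diameter $\frac12$. Fix a number $a\ge10^4$, sufficiently large in terms of $Z$. Choose maximal $a^{-n}$-separated sets $Z_0\subset Z_1\subset\cdots$, and let $V_n:=\{n\}\times Z_n$. For $v=(n,z)$ we write
\[
|v|:=n,\qquad r_v:=a^{-n},\qquad KB_v:=\{z'\in Z:d(z,z')<Kr_v\}.
\]
We call $|v|$ the level of $v$. In expressions such as $d(u,v)$ or $u\in B_v$, a vertex stands for its point of $Z$. The balls $B_v$, $v\in V_n$, cover $Z$.

The \emph{hyperbolic filling} $\F$ is the graph on $\bigcup_nV_n$ with two kinds of edges. Distinct $u,v\in V_n$ are joined by a horizontal edge if $32B_u\cap32B_v\neq\emptyset$. Each vertex of $V_{n+1}$ is joined to a nearest vertex of $V_n$, called its parent. We count a vertex among its own ancestors. The following facts are immediate.
\begin{itemize}
\item If $v$ is an ancestor of $w$, then $d(v,w)<2r_v$.
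\item Two vertices $u\ne v$ of the same level are adjacent if $d(u,v)<32r_v$, and only if $d(u,v)<64r_v$.
\item By doubling, $KB_v$ contains at most $C(K)C^j$ vertices of level $|v|+j$. If $Z$ is Ahlfors $s$-regular, it contains at most $C(K)a^{js}$ of them. In particular, $\F$ has bounded degree.
\item By uniform perfectness and the choice of $a$, every vertex has at least two children.
\end{itemize}

\begin{defi}\label{def:host}
A \emph{hyperbolic host graph} is a connected graph $X$ of bounded degree that is quasi-isometric to the filling of a space $Z$ as above. We write $Q(X)$ for the conformal dimension of $Z$.
\end{defi}

We use the following standard facts; see \cite{BS,BP,BuS}. The filling is Gromov hyperbolic with boundary $Z$. Two fillings are quasi-isometric if and only if the underlying spaces are quasisymmetric. A Cayley graph of a non-elementary hyperbolic group is quasi-isometric to the filling of its boundary with a visual metric. Thus $Q(X)$ is well defined and finite. Moreover, for every $\varepsilon>0$ we may choose $Z$ to be Ahlfors regular of dimension less than $Q(X)+\varepsilon$.

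Since every vertex has two children, $|\delta\Omega|\ge|\Omega|$ for finite $\Omega\subset\F$. Non-amenability is a quasi-isometry invariant, so in a hyperbolic host graph
\begin{equation}\label{eq:nonam}
c|\Omega|\le|\delta\Omega|\le C|\Omega|.
\end{equation}

For $v\in V_n$ and $k\ge1$, let $\Gamma_k(v)$ be the set of simple horizontal paths in $V_{n+k}$ that start in $B_v$ and are stopped at their first vertex outside $2B_v$. These paths lie in $3B_v$ and have diameter at least $r_v$ for the metric $d$. Put
\[
\Mod_p\Gamma_k(v):=\inf\Big\{\sum_{w\in V_{n+k}}\rho(w)^p:\ \rho\ge0,\ \sum_{w\in\gamma}\rho(w)\ge1\ \text{for all }\gamma\in\Gamma_k(v)\Big\}.
\]

\begin{theorem}[Carrasco Piaggio \cite{Ca}, Keith--Kleiner; see also \cite{Mu}]\label{thm:CKK}
The conformal dimension of $Z$ is the infimum of the numbers $p>0$ such that
\[
\liminf_{k\to\infty}\ \sup_{v\in\F}\Mod_p\Gamma_k(v)=0.
\]
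\end{theorem}

For the upper bounds we need a decomposition theorem that goes back to Korevaar \cite{Ko}.

\begin{theorem}[Grigor'yan--Netrusov--Yau \cite{GNY}]\label{thm:GNY}
Let $(W,\varrho)$ be a compact doubling metric space with a finite non-atomic Borel measure $m$. For every $k\ge1$ there are annuli $U_i=\{R_i'\le\varrho(x_i,\cdot)<R_i\}$, $1\le i\le k$, such that $m(U_i)\ge c\,m(W)/k$ and the annuli $2U_i:=\{R_i'/2\le\varrho(x_i,\cdot)<2R_i\}$ are pairwise disjoint. The constant $c$ depends only on the doubling constant.
\end{theorem}

\section{The proof of the upper bounds}\label{sec:3}

Throughout this section $X$ is a hyperbolic host graph, $s>Q(X)$ and $s\ge1$.

\begin{lem}\label{lem:test}
Let $Y\subset X$ be finite and $1\le k\le c|Y|$. There are functions $f_1,\dots,f_k:X\to[0,1]$ with disjoint supports such that
\[
|\{y\in Y:f_i(y)\ge\tfrac12\}|\ge\frac{c|Y|}{k},\qquad \sum_{x\sim y}|f_i(x)-f_i(y)|^s\le C .
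\]
\end{lem}

\begin{proof}
Choose $Z$ Ahlfors $s_0$-regular with $s_0<s$, and a quasi-isometry $\phi:X\to\F$. Give $W:=Z\times[0,2]$ the sum metric $\varrho$, and put $\iota(v):=(v,r_v)\in W$. Adjacent vertices satisfy $\varrho(\iota u,\iota v)\le Cr_v$, and distinct vertices satisfy $\varrho(\iota u,\iota v)\ge\frac12\max\{r_u,r_v\}$. Hence for each $x\in W$, at most one vertex $v$ satisfies $\varrho(x,\iota v)<r_v/5$. We call it exceptional for $x$.

Let $\psi_{x,R}:=\min\{1,(2-\varrho(x,\cdot)/R)_+\}$ for $R>0$, and $\psi_{x,0}:=0$. The function $\psi_{x,R}\circ\iota$ can vary only along edges with an end $v$ such that $\varrho(x,\iota v)<2R$. There it varies by at most $\min\{1,Cr_v/R\}$. If $r_v>10R$, such a vertex is exceptional. On a level with $r_v\le10R$ there are at most $C(R/r_v)^{s_0}$ such vertices. Since $s>s_0$, summing over the levels shows that the $s$-energy of $\psi_{x,R}\circ\iota$ on $\F$ is at most $C$.

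For $y\in Y$ and $v=\phi(y)$, spread a unit mass uniformly over the segment $\{v\}\times[r_v,1.01r_v]$. Apply Theorem~\ref{thm:GNY} to the sum of these masses, and set
\[
\psi_i:=\min\{\psi_{x_i,R_i},\,1-\psi_{x_i,R_i'/2}\},\qquad f_i:=\psi_i\circ\iota\circ\phi .
\]
The function $\psi_i$ vanishes outside $2U_i$, so the supports are disjoint. The energy bound passes to $X$ because $\phi$ is regular. If $v$ is not exceptional for $x_i$ and its segment meets $U_i$, then $R_i'/1.05\le\varrho(x_i,\iota v)\le R_i/0.95$, and so $\psi_i(\iota v)\ge\frac12$. Therefore $f_i\ge\frac12$ at no fewer than $c|Y|/k-C$ points of $Y$. This suffices when $|Y|/k$ is large.
\end{proof}

\begin{pro}\label{pro:upper}
If $1\le p\le s$, then $\mu_p(A)\le C|A|^{-p/s}$ for all finite $A\subset X$ with $|A|\ge2$. If $s\ge2$, then $\lambda_k(\Omega)\le C(k/|\Omega|)^{2/s}$ for all finite $\Omega\subset X$ and all $k\le|\delta\Omega|$.
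\end{pro}

\begin{proof}
For the first claim we may assume that $A$ is large. Apply Lemma~\ref{lem:test} with $Y=A$ and $k=2$. The function $f_1$ is at least $\frac12$ on $c|A|$ points of $A$ and vanishes on $c|A|$ others. By H\"older's inequality, $\En_p(f_1;A)\le C|A|^{1-p/s}$. The claim follows.

For the second claim, \eqref{eq:nonam} and the bound $\lambda_k\le C$ allow us to assume that $k/|\delta\Omega|$ is small. Take $2k$ functions from Lemma~\ref{lem:test} with $Y=\delta\Omega$. Keep $k$ of them whose supports meet $\bar\Omega$ in at most $|\bar\Omega|/k$ vertices. By H\"older's inequality and \eqref{eq:nonam}, they satisfy
\[
D_\Omega(f_i)\le C(|\Omega|/k)^{1-2/s},\qquad\sum_{\delta\Omega}f_i^2\ge c|\Omega|/k .
\]
An edge meets at most two supports, so $D_\Omega(\sum t_if_i)\le2\sum t_i^2D_\Omega(f_i)$. Now apply \eqref{eq:minmax}.
\end{proof}

\section{The proof of the lower bounds}\label{sec:4}

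In this section we work in the filling $\F$ of a space $Z$ of conformal dimension $Q>1$, and we put $q:=Q/(Q-1)$.

We first construct a random path that is spread out at many scales simultaneously. The first two steps of the proof are a dual form of the submultiplicativity of modulus \cite{BK,Ca}, in the spirit of Keith and Laakso \cite{KL}.

\begin{pro}\label{pro:path}
There is a constant $C$ with the following property. For every $N\ge1$ there are a vertex $v$ of some level $n$, an integer $m\ge n+N+2$, and a random horizontal path $\gamma\subset V_m\cap3B_v$ of diameter at least $r_v$, such that the function
\[
\nu(u):=\PP(\gamma\cap100B_u\ne\emptyset)
\]
satisfies
\begin{gather}
\sum_{u\in V_l}\nu(u)^q\le C\qquad\text{for } n<l\le n+N,\label{eq:level}\\
|\{u:\ n<|u|\le n+N,\ \nu(u)>\theta\}|\le C\theta^{-q}\qquad\text{for }0<\theta\le1.\label{eq:weak}
\end{gather}
\end{pro}

The point of \eqref{eq:weak} is that it counts all levels together, with a constant independent of $N$.

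\begin{proof}
\emph{Step 1: the choice of the scale.} The load of a random path in $\Gamma_k(v)$ is the function $\eta(w):=\PP(w\in\gamma)$ on $V_{|v|+k}$. For $1<t<\infty$, let $e_k(t)\in(0,\infty]$ be the infimum of $\|\eta\|_t$ over all $v$ and all random paths in $\Gamma_k(v)$.

Suppose that $\eta$ minimizes $\|\eta\|_t$ for a given $v$. The first variation gives $\sum_{w\in\gamma}\eta(w)^{t-1}\ge\|\eta\|_t^t$ for every $\gamma\in\Gamma_k(v)$. Using $\rho=\eta^{t-1}/\|\eta\|_t^t$ in the definition of modulus, we get
\begin{equation}\label{eq:dual}
\sup_v\Mod_p\Gamma_k(v)\le e_k(t)^{-p},\qquad p=t/(t-1).
\end{equation}

Write $e_k:=e_k(q)$. We claim that there is $k\ge N+2$ such that
\begin{equation}\label{eq:goodk}
e_k<\infty\qquad\text{and}\qquad e_k\le2e_{k-j}\quad\text{for }1\le j\le N+1 .
\end{equation}
Otherwise $e_k\ge2\min_{1\le j\le N+1}e_{k-j}$ for all $k\ge N+2$, and so $e_k$ grows exponentially. A load is supported on at most $C^k$ vertices. Hence H\"older's inequality gives $e_k(t)\ge C^{-k(1/q-1/t)}e_k$ for $t>q$, and $e_k(t)\to\infty$ if $t$ is close enough to $q$. By \eqref{eq:dual} and Theorem~\ref{thm:CKK}, we obtain $Q\le t/(t-1)<Q$. This contradiction proves the claim.

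Fix such a $k$. Choose $v$ and a random path $\gamma\in\Gamma_k(v)$ whose load satisfies $\|\eta\|_q\le2e_k$. Put $n:=|v|$ and $m:=n+k$. Let $\omega$ be the probability measure on $Z$ that gives mass $\eta(w)^q/\|\eta\|_q^q$ to each $w\in V_m$.

\emph{Step 2: one level.} Let $|u|=n+j$ with $1\le j\le N+1$. If $\gamma$ meets $B_u$, then it also leaves $2B_u$, because its diameter exceeds $4r_u$. So it contains a member of $\Gamma_{k-j}(u)$, which lies in $3B_u$. Conditioning on this event, we get $e_{k-j}\PP(\gamma\cap B_u\ne\emptyset)\le\|\eta\mathbf 1_{3B_u}\|_q$. By \eqref{eq:goodk},
\begin{equation}\label{eq:omega}
\PP(\gamma\cap B_u\ne\emptyset)^q\le4^q\,\omega(3B_u).
\end{equation}
Covering $100B_u$ by boundedly many balls of the same level gives $\nu(u)^q\le C\omega(104B_u)$. On each level these balls have bounded overlap, and \eqref{eq:level} follows.

\emph{Step 3: all levels.} Let $u$ belong to the set in \eqref{eq:weak}. The steps of $\gamma$ are shorter than $r_u/100$, and its diameter exceeds $400r_u$. So whenever $\gamma$ meets $100B_u$, it also meets $200B_u\setminus199B_u$. Cover each of these two sets by boundedly many balls of level $|u|+1$, and apply \eqref{eq:omega}. We obtain
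\[
\omega(101B_u)\ge c\theta^q,\qquad\omega(201B_u\setminus198B_u)\ge c\theta^q .
\]
Sample $C\theta^{-q}$ independent points with law $\omega$. If $C$ is large, the sample meets both sets with probability at least $\frac12$. Hence there is a set $Y\subset Z$ with $|Y|\le C\theta^{-q}$ that meets both sets for at least half of the vertices $u$ counted in \eqref{eq:weak}.

Order $Y$ as $y_1,y_2,\dots$, choosing each point as far as possible from the previous ones. Put $\rho_1:=\infty$ and $\rho_i:=d(y_i,\{y_1,\dots,y_{i-1}\})$ for $i\ge2$. This sequence is non-increasing, and every point of $Y$ is within distance $r$ of $\{y_i:\rho_i>r\}$.

Suppose that $Y$ meets both sets for $u$. Then it contains two points of $201B_u$ whose distance lies between $97r_u$ and $302r_u$. These are within distance $r_u$ of two distinct points $y_{i'},y_i$ with $i'<i$ and $\rho_i>r_u$. Thus
\[
r_u<\rho_i\le304r_u,\qquad d(y_i,u)\le202r_u .
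\]
For a given $i$, only boundedly many vertices $u$ satisfy these inequalities. This proves \eqref{eq:weak}.
\end{proof}

Next we replace $\gamma$ by a coarser path whose level may vary from place to place. We keep the notation of Proposition~\ref{pro:path} and fix an integer $1\le j\le N$.

\begin{defi}
A \emph{stopping set} is a set $H\subset\F$ that contains all vertices of level less than $n+j$, contains no vertex of level at least $n+N$, and satisfies
\begin{equation}\label{eq:stop}
u\in H,\quad |u'|<|u|,\quad d(u,u')\le90r_{u'}\quad\Longrightarrow\quad u'\in H.
\end{equation}
For $w\in V_m$, let $\sigma(w)$ be the ancestor of $w$ of least level that is not in $H$. We put
\[
P_\gamma:=\sigma(\gamma),\qquad S_\gamma:=\{x:\ |x|\ge n+j,\ x\text{ is an ancestor of a vertex of }P_\gamma\},\qquad T_\gamma:=S_\gamma\cap V_{n+j}.
\]
\end{defi}

The set $T_\gamma$ does not depend on $H$. If $x\in S_\gamma$, then $\gamma$ meets $2B_x$. Hence $x\in5B_v$ and
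\begin{equation}\label{eq:load}
\PP(x\in S_\gamma)\le\nu(x).
\end{equation}

For $A_0\subset\F$, let $A_0^+$ be the set of vertices within graph distance $2$ of $A_0$. Let $A\supset A_0^+$ be finite, $p\ge1$ and $f\in\R^A$. For $x\in A_0$, let $g(x)$ be the maximum of $|f(x)-f(y)|$ over $y\in\{x\}^+$, and put $g:=0$ outside $A_0$. Define
\[
g^*(x):=\Big(\sum_{i\ge0}a^{-i/2}\sum_{y\in V_{|x|+i}\cap6B_x}g(y)^p\Big)^{1/p}.
\]
Given $y$ and $i$, the term $g(y)^p$ occurs for boundedly many $x$. Therefore
\begin{equation}\label{eq:gstar}
\sum_xg(x)^p\le\sum_xg^*(x)^p\le C\En_p(f;A).
\end{equation}

\begin{lem}\label{lem:stop}
For every stopping set and every value of $\gamma$, the following hold, with constants independent of $N$, $j$ and $H$.
\begin{enumerate}[\rm(a)]
\item The set $S_\gamma^+$ is connected, $\sum_{x\in P_\gamma}r_x\ge c_0r_v$, and $|T_\gamma|\ge c_0a^j$.
\item Suppose that $S_\gamma\subset A_0$, and put $o_\gamma:=\sum_{y\in P_\gamma}g(y)$. Then
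\[
|f(x)-f(x')|\le Cg^*(x)+o_\gamma\qquad\text{for all }x\in S_\gamma,\ x'\in P_\gamma .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $w,w'$ be consecutive vertices of $\gamma$, with $l:=|\sigma(w)|\le|\sigma(w')|$. If $|\sigma(w')|\ge l+2$, then the ancestor of $w'$ of level $l+1$ lies in $H$. By \eqref{eq:stop} this forces $\sigma(w)\in H$, which is false. So $|\sigma(w')|\le l+1$. The ancestor of $w'$ of level $l$ is equal or adjacent to $\sigma(w)$. Hence $\sigma(w)$ and $\sigma(w')$ are at graph distance at most $2$.

It follows that any two vertices of $P_\gamma$ are joined by a sequence of distinct vertices of $P_\gamma$ in which consecutive terms are at graph distance at most $2$. A step from $x$ has $d$-length at most $Cr_x$, and $\gamma$ has diameter at least $r_v$. This proves the first two claims of (a). The third is the second one applied to $H=\{u:|u|<n+j\}$. We also see that $f$ oscillates by at most $o_\gamma$ on $P_\gamma$.

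To prove (b), it remains to find a vertex of $P_\gamma$ at which $f$ is within $Cg^*(x)$ of $f(x)$. Put $l:=|x|$, and choose $w_0\in\gamma$ such that $x$ is an ancestor of $\sigma(w_0)$. The path $\gamma$ has diameter greater than $2r_x$ and steps shorter than $64a^{-m}$. So for each $t\in[0,r_x]$ we can choose $w\in\gamma$ with $|d(w,w_0)-t|\le64a^{-m}$. Then $w\in4B_x$.

Take $t$ uniformly at random, keeping $\gamma$ fixed, and let $y_i\in6B_x$ be the ancestor of $w$ of level $l+i$. If $y_i=y$, then $|d(y,w_0)-t|\le66r_y$. Hence
\begin{equation}\label{eq:frost}
\PP(y_i=y)\le132\,a^{-i}\qquad\text{for every }y.
\end{equation}

The vertex $y_0$ is equal or adjacent to $x$. The parent of $x$ lies in $H$, so \eqref{eq:stop} shows that all ancestors of $w$ of level at most $l-2$ lie in $H$. Thus $\sigma(w)$ is either the parent of $y_0$ or one of the $y_i$. In the second case, the vertices $y_0,y_1,\dots,\sigma(w)$ all belong to $S_\gamma$. In both cases
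\[
|f(x)-f(\sigma(w))|\le g(x)+\sum_{i=1}^{m-l}g(y_i).
\]
By Jensen's inequality and \eqref{eq:frost},
\[
\EE\, g(y_i)\le\Big(132\,a^{-i}\sum_{y\in V_{l+i}\cap6B_x}g(y)^p\Big)^{1/p}\le Ca^{-i/(2p)}g^*(x).
\]
Summing over $i$, we get $\EE|f(x)-f(\sigma(w))|\le Cg^*(x)$, as required.
\end{proof}

We can now treat the critical exponent. Here the gain comes from averaging over many levels.

\begin{pro}\label{pro:crit}
If $p=Q$, then $\sup_{A\subset\F}|A|\,\mu_p(A)=\infty$.
\end{pro}

\begin{proof}
Fix an integer $L\ge2$, and choose $j$ with $c_0a^j\ge L$. Take $\gamma$ from Proposition~\ref{pro:path}, where $N\ge2j$ is to be chosen. The set $T_\gamma$ has at least $L$ elements and lies in $V_{n+j}\cap5B_v$, whose size is bounded in terms of $j$. So there is a set $U\subset V_{n+j}$ with
\[
|U|=L,\qquad\PP(U\subset T_\gamma)\ge c_L>0,
\]
where $c_L$ does not depend on $N$. Let $A_0$ consist of the ancestors of levels $n+j,\dots,n+N$ of the vertices of all possible paths $\gamma$ with $U\subset T_\gamma$. By Lemma~\ref{lem:stop}(a), $A_0^+$ is connected.

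Let $A\supset A_0^+$ be finite and $f\in\R^A$, and write $\En:=\En_p(f;A)$. Choose $u_0\in U$ minimizing $g^*$ on $U$. For $n+j\le l\le n+N$, apply Lemma~\ref{lem:stop}(b) to the stopping set $\{u:|u|<l\}$, and write $o_\gamma^l$ for the corresponding sum. Whenever $U\subset T_\gamma$, we get
\[
|f(u)-f(u_0)|\le Cg^*(u)+2o_\gamma^l\qquad\text{for all }u\in U.
\]
We average over $l$, and over $\gamma$ conditioned on $U\subset T_\gamma$. Since $q$ is conjugate to $p$, H\"older's inequality together with \eqref{eq:load} and \eqref{eq:level} bounds the average of $o^l_\gamma$ by
\[
\frac{2}{c_LN}\sum_{l=n+j}^{n+N}\sum_{y\in V_l}\nu(y)g(y)\le\frac{CN^{1/q}}{c_LN}\|g\|_p\le\frac{C\En^{1/p}}{c_LN^{1/p}} .
\]
Choose $N\ge Lc_L^{-p}$. Then \eqref{eq:gstar} gives
\begin{equation}\label{eq:stek}
\sum_{u\in U}|f(u)-f(u_0)|^p\le C\En ,
\end{equation}
with $C$ independent of $L$. This is a uniform Steklov inequality with $L$ boundary vertices.

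It remains to replace $U$ by a set that carries most of the volume. Choose an integer $b$ with $2^b\ge|A_0^+|^p$. For $u\in U$, let $\mathcal T_u$ be a complete binary tree of depth $b$ with root $u$, made of descendants of $u$. These trees are pairwise disjoint. Put $A:=A_0^+\cup\bigcup_{u\in U}\mathcal T_u$.

Let $x\in\mathcal T_u$, and let $\xi_1,\xi_2,\dots$ be the increments of $f$ along the path from $u$ to $x$. By H\"older's inequality, $|f(x)-f(u)|^p\le C\sum_i(3/2)^i|\xi_i|^p$. An edge of depth $i$ is used by at most $2^{b-i+1}$ vertices $x$. Therefore
\[
\sum_{x\in\mathcal T_u}|f(x)-f(u)|^p\le C2^b\En_p(f;\mathcal T_u).
\]
As $A_0^+$ is connected, we also have $\sum_{A_0^+}|f-f(u_0)|^p\le|A_0^+|^p\En\le2^b\En$. Combining these bounds with \eqref{eq:stek}, we obtain
\[
\sum_A|f-f(u_0)|^p\le C2^b\En .
\]
Since $|A|\ge L2^b$, it follows that $|A|\mu_p(A)\ge cL$. As $L$ is arbitrary, the proposition follows.
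\end{proof}

To obtain a polynomial gain for $p<Q$, we replace the pigeonhole choice of $U$ by an expander. The following lemma is standard.

\begin{lem}\label{lem:exp}
Let $J$ be a finite graph with $e\ge1$ edges and vertex weights $\pi(x)\ge\max\{1,\deg x\}$ of total weight $W$. Put $\kappa:=e/(W\log_2W)$. Then $J$ has an induced subgraph $J'$ with at least two vertices such that
\begin{equation}\label{eq:cheeger}
|E(S,J'\setminus S)|\ge\kappa\min\{\pi(S),\pi(J'\setminus S)\}\qquad\text{for all }S\subset J',
\end{equation}
where $E(S,S')$ is the set of edges between $S$ and $S'$. Moreover, for $p\ge1$ and $F\in\R^{J'}$,
\begin{equation}\label{eq:poinc}
\min_t\sum_{x\in J'}\pi(x)|F(x)-t|^p\le(p/\kappa)^p\,\En_p(F;J').
\end{equation}
\end{lem}

\begin{proof}
If there is no such subgraph, we can split $J$ repeatedly along cuts violating \eqref{eq:cheeger} until only single vertices remain. Charge each cut to its lighter side. A vertex is on the lighter side at most $\log_2W$ times, so $e<\kappa W\log_2W$, a contradiction.

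Now let $t$ be a $\pi$-median of $F$, and let $G=(F-t)_+$ or $G=(F-t)_-$. Apply \eqref{eq:cheeger} to the level sets of $G^p$, and then use H\"older's inequality and $\deg\le\pi$. This gives
\[
\kappa\sum\pi G^p\le\sum_{\{x,y\}:\,x\sim y}|G(x)^p-G(y)^p|\le p\,\En_p(G;J')^{1/p}\Big(\sum\pi G^p\Big)^{1-1/p}.
\]
Adding the resulting bounds for the two signs yields \eqref{eq:poinc}.
\end{proof}

\begin{pro}\label{pro:sub}
Let $1\le p<Q$, and let $\varepsilon>0$ be small in terms of $p$ and $Q$. Suppose that $Z$ is Ahlfors regular of dimension at most $s:=Q+\varepsilon$. Then for arbitrarily large $\ell$ there is a finite set $A\subset\F$ with
\[
\mu_p(A)\ge c\,\ell^{-p-K\varepsilon},\qquad|A|\ge c\,\ell^{\,p+1-p/Q-K\varepsilon},
\]
where $K$ depends only on $p$ and $Q$.
\end{pro}

\begin{proof}
We write $x\preceq y$ if $x\le C\ell^{K\varepsilon}y$ for some $K$ depending only on $p$ and $Q$. For a large integer $j$, put
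\[
h:=a^j,\qquad\ell:=h^{Q/(Q-p)},\qquad\theta:=\ell^{1-Q},\qquad\Delta:=(\ell/h)^{Q-1}.
\]
Then
\begin{equation}\label{eq:param}
\theta^{-q}=\ell^Q,\qquad\theta^{1-q}=\ell,\qquad h^s\le\ell^Q,\qquad\Delta=h\ell^{p-1}=\ell^{\,p-p/Q}.
\end{equation}

\emph{Step 1: the stopping set.} Take $\gamma$ from Proposition~\ref{pro:path}, with $N$ larger than $j$ and than the right-hand side of \eqref{eq:weak}. Call $u$ heavy if $n<|u|\le n+N$ and $\nu(u)>\theta$. If $|u'|<|u|$ and $d(u,u')\le90r_{u'}$, then $100B_u\subset100B_{u'}$. In particular, the ancestors of level greater than $n$ of a heavy vertex are heavy. By \eqref{eq:weak} and the choice of $N$, no vertex of level $n+N$ is heavy. So the heavy vertices, together with all vertices of level less than $n+j$, form a stopping set.

Every vertex $x$ that can occur in $P_\gamma$ satisfies $\nu(x)\le\theta$. It either lies in $V_{n+j}\cap5B_v$ or is a child of a heavy vertex. By \eqref{eq:weak} and \eqref{eq:param}, there are at most $C\ell^Q$ such vertices.

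\emph{Step 2: typical paths.} We show that each of the following properties holds with probability at least $\frac9{10}$, for suitable constants $C_1,C_2$:
\begin{enumerate}[(i)]
\item $|S_\gamma|\le C_1\ell$;
\item $|P_\gamma|\succeq\ell$;
\item $T_\gamma$ contains at least $c_0h/2$ vertices $u$ with $\nu(u)\le\tau:=C_2h^{1-Q}$.
\end{enumerate}

All vertices of $S_\gamma\setminus P_\gamma$ are heavy. Summing \eqref{eq:weak} over dyadic values of $\nu$ gives $\sum_{u\ \mathrm{heavy}}\nu(u)\le C\theta^{1-q}$. By \eqref{eq:load} and Step 1,
\[
\EE|S_\gamma|\le C\theta^{1-q}+C\theta\ell^Q\le C\ell .
\]
Markov's inequality gives (i).

For $0<\zeta<1$, we have
\[
\EE\sum_{x\in P_\gamma,\ r_x\ge\zeta r_v}r_x\le C\theta r_v\sum_{i\ge0:\ a^{-i}\ge\zeta}a^{i(s-1)}\le C\theta\zeta^{1-s}r_v .
\]
Choose $\zeta$ to be a large constant multiple of $\theta^{1/(s-1)}$, so that the right-hand side is at most $c_0r_v/20$. By Markov's inequality and Lemma~\ref{lem:stop}(a), with probability at least $\frac9{10}$ we have
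\[
|P_\gamma|\ge\frac{c_0}{2\zeta}\ge c\,\ell^{(Q-1)/(s-1)} .
\]
This is (ii).

By \eqref{eq:level} and \eqref{eq:load}, the expected number of $u\in T_\gamma$ with $\nu(u)>\tau$ is at most $C\tau^{1-q}=CC_2^{1-q}h$. Since $|T_\gamma|\ge c_0h$, we get (iii) for $C_2$ large.

\emph{Step 3: sampling.} Draw $M:=\lceil1/\theta\rceil$ independent copies of $\gamma$, conditioned on (i)--(iii). Repeated paths are treated as distinct. The conditioning at most doubles probabilities. So the expected number of sets $P_\gamma$ containing a given vertex is at most $4$. If $\nu(u)\le\tau$, the expected number of sets $T_\gamma$ containing $u$ is at most $2M\tau\le C\Delta$.

A sum of independent indicators with mean at most $t/6$ exceeds $t$ with probability at most $2^{-t}$. Only $C\ell^Q$ vertices are involved, and $\Delta$ is a positive power of $\ell$. By a union bound, we can fix a sample such that
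\begin{equation}\label{eq:cong}
\text{each vertex lies in at most $C\log\ell$ of the sets $P_\gamma$,}
\end{equation}
and each $u$ with $\nu(u)\le\tau$ lies in at most $\Delta':=C\Delta$ of the sets $T_\gamma$.

\emph{Step 4: an expander.} Let $h':=\lceil c_0h/2\rceil$. We define a bipartite graph $J$ whose two sides are the sampled paths and the set $V_{n+j}\cap5B_v$. Join each path $\gamma$ to exactly $h'$ vertices $u\in T_\gamma$ with $\nu(u)\le\tau$. Give weight $h'$ to the paths and weight $\Delta'$ to the vertices $u$. The number of edges is $Mh'\ge c\ell^{Q-1}h$, and the total weight is at most
\[
Mh'+C\Delta h^s\le C\ell^{Q-1}h^{1+\varepsilon}.
\]
Lemma~\ref{lem:exp} therefore gives a subgraph $J'$ with $\kappa\succeq1$. In particular, $\kappa h'>1$ when $\varepsilon$ is small and $j$ is large.

Let $\mathcal C$ be the set of paths in $J'$. Since $J'$ is connected and has at least two vertices, it contains a vertex $u\in V_{n+j}$ of degree $k\ge1$ in $J'$. Apply \eqref{eq:cheeger} with $S=\{u\}$. We get $k\ge\kappa\min\{\Delta',h'k\}$, and hence $|\mathcal C|\ge k\ge\kappa\Delta'$.

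Now put
\[
A_0:=\bigcup_{\gamma\in\mathcal C}S_\gamma,\qquad A:=A_0^+ .
\]
By (ii) and \eqref{eq:cong}, we have $|A|\succeq|\mathcal C|\,\ell\succeq\Delta\ell=\ell^{\,p+1-p/Q}$.

\emph{Step 5: the Poincar\'e inequality.} Let $f\in\R^A$, and write $\En:=\En_p(f;A)$. By H\"older's inequality, (i), \eqref{eq:cong} and \eqref{eq:gstar},
\begin{equation}\label{eq:osc}
\sum_{\gamma\in\mathcal C}o_\gamma^p\le C\ell^{p-1}\sum_{\gamma\in\mathcal C}\sum_{y\in P_\gamma}g(y)^p\preceq\ell^{p-1}\En .
\end{equation}
Define $F$ on $J'$ as follows. For a vertex $u$, put $F(u):=f(u)$. For a path $\gamma$, let $F(\gamma)$ be the value of $f$ at some vertex of $P_\gamma$. By Lemma~\ref{lem:stop}(b),
\begin{equation}\label{eq:local}
|f(x)-F(\gamma)|\le Cg^*(x)+o_\gamma\qquad\text{for }x\in S_\gamma,\ \gamma\in\mathcal C.
\end{equation}
Sum the $p$-th power of \eqref{eq:local} over the edges of $J'$. Using \eqref{eq:gstar}, \eqref{eq:osc} and $\Delta=h\ell^{p-1}$, we get
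\[
\En_p(F;J')\le C\Delta'\sum_ug^*(u)^p+Ch'\sum_{\gamma\in\mathcal C}o_\gamma^p\preceq h\ell^{p-1}\En .
\]
The paths have weight $h'$, so \eqref{eq:poinc} provides $t\in\R$ with
\[
\sum_{\gamma\in\mathcal C}|F(\gamma)-t|^p\preceq\ell^{p-1}\En .
\]
Finally, assign each $x\in A_0$ to one path $\gamma\in\mathcal C$ with $x\in S_\gamma$. By \eqref{eq:local} and (i),
\[
\sum_{A_0}|f-t|^p\le C\sum_xg^*(x)^p+C\ell\sum_{\gamma\in\mathcal C}\big(o_\gamma^p+|F(\gamma)-t|^p\big)\preceq\ell^p\En .
\]
Since $\sum_A|f-t|^p\le C\sum_{A_0}|f-t|^p+C\En$, we conclude that $\mu_p(A)\succeq\ell^{-p}$.
\end{proof}

\section{The proofs of the main results}\label{sec:5}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
For (b), choose $Z$ Ahlfors regular of dimension at most $Q+\varepsilon$. The sets of Proposition~\ref{pro:sub} are arbitrarily large and satisfy
\[
\mu_p(A)\ge c|A|^{-\beta_\varepsilon},\qquad\beta_\varepsilon:=\frac{p+K\varepsilon}{p+1-p/Q-K\varepsilon}.
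\]
As $\varepsilon\to0$, we have $\beta_\varepsilon\to\frac{pQ}{pQ+Q-p}$. Fix $\varepsilon$ with $\beta_\varepsilon<\beta$, and apply Lemma~\ref{lem:transfer}(a) to a quasi-isometry $\F\to X$. For large sets the constants are absorbed, and (b) follows.

For (a), if $p>Q$, apply Proposition~\ref{pro:upper} with $s=p$. If $p=Q$, apply Proposition~\ref{pro:crit} and Lemma~\ref{lem:transfer}(a); the sets obtained are large because $\mu_p\le C$. If $p<Q$, apply (b) with some $\beta<1$. The formula for $p_\Lambda$ follows, since $\mathcal P_p(r)=O(r^{1-1/p})$ is equivalent to $\sup_A|A|\mu_p(A)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
If $Q(X)<2$, then Proposition~\ref{pro:upper} with $s=2$ and \eqref{eq:nonam} give (iii) of Theorem~\ref{thm:1}. Clearly (iii) implies (ii). If $Q(X)\ge2$, then Theorem~\ref{thm:3}(a) gives sets $\Omega_i$ with $|\Omega_i|\mu_2(\Omega_i)\to\infty$. By Lemma~\ref{lem:transfer}(b) and \eqref{eq:nonam}, $|\delta\Omega_i|\lambda_2(\Omega_i)\to\infty$, so (ii) fails.

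The upper bound in Theorem~\ref{thm:2} is Proposition~\ref{pro:upper}. The lower bound follows from Lemma~\ref{lem:transfer}(b) and Theorem~\ref{thm:3}(b), applied with $p=2$ and a slightly smaller $\beta$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:1} and~\ref{cor:2}]
Let $p>\max\{1,Q(X')\}$. By Theorem~\ref{thm:3}(a), $|A|\mu_p(A)$ is bounded in $X'$. By Lemma~\ref{lem:transfer}(a), it is bounded in $X$. Hence $p>Q(X)$, which proves the first inequality.

For $H\le G$, only the case $Q(G)<1$ remains. In that case the boundary of $G$ is totally disconnected, so $G$ is virtually free. Then $H$ is virtually free as well, and $Q(H)=0$.

For Corollary~\ref{cor:2}, Proposition~\ref{pro:upper} gives $\mathcal P_1(r)\le Cr^{1-1/s}$ for every $s>\max\{1,Q\}$. If $Q>1$, then Theorem~\ref{thm:3}(b) gives $\mathcal P_1(r)\ge r^{\alpha}$ for arbitrarily large $r$, whenever $\alpha<\frac{Q-1}{2Q-1}$.
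\end{proof}

We end with two examples in real hyperbolic space.

\begin{exa}\label{ex:1}
Let $X$ be a Cayley graph of a cocompact lattice in $\mathrm{Isom}(\HH^{n+1})$, so that $Q(X)=n$. By Theorem~\ref{thm:1}, the Weinstock-type inequality holds only for $n=1$. A horosphere gives a regular map $\Z^n\to X$, and cubes $A\subset\Z^n$ satisfy $\mu_2(A)\ge c|A|^{-2/n}$. By Lemma~\ref{lem:transfer}, there are arbitrarily large sets $\Omega\subset X$ with $\lambda_2(\Omega)\ge c|\Omega|^{-2/n}$. So the condition $s>Q$ in Theorem~\ref{thm:2} cannot be relaxed to allow any $s<Q$.
\end{exa}

\begin{exa}
Let $G$ be a non-elementary hyperbolic group acting properly by isometries on $\HH^{n+1}$, where $n\ge1$. An orbit map gives a regular map into the graph of Example~\ref{ex:1}. Hence $Q(G)\le n$ by Corollary~\ref{cor:1}, whether or not the action is convex cocompact.

If $n=2$ and the action is convex cocompact but not cocompact, then the limit set is Ahlfors regular of dimension less than two \cite{Su}. Every Cayley graph of $G$ then satisfies $\lambda_k(\Omega)\le Ck/|\delta\Omega|$. Thus, among non-elementary convex cocompact Kleinian groups, the Weinstock-type inequality fails exactly for the cocompact ones.
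\end{exa}

\end{document}
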